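\documentclass[reqno,oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We show that the trivial representation of Higman's group is isolated from the unitary representations in which a generator has absolutely continuous spectrum. It follows that every homomorphism from Higman's group to the unitary group of the hyperfinite $\mathrm{II}_1$ factor, or of a free group factor, is trivial. The same method shows that the group fails the $M_d$-approximation property for all $d\geq4$.
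\end{abstract}

\title{Higman's group and the hyperfinite factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{Higman's group} is the group with presentation
$$
H=\la\, a_i\ (i\in\Z/4\Z) \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2 \,\ra .
$$
Each subgroup $B_i=\la a_i,a_{i+1}\ra$ is a copy of the solvable Baumslag--Solitar group $\BS(1,2)$, and $H$ is obtained from these four subgroups by iterated amalgamation. The group was introduced for the following reason.

\begin{thm}[\cite{Higman}]\label{thm:higman}
The group $H$ is infinite and has no non-trivial finite quotient.
\end{thm}

Since finitely generated linear groups are residually finite, all finite-dimensional representations of $H$ are trivial. This has made $H$ a test case for approximation properties. Thom \cite{Thom} proved that $H$ cannot be approximated by finite groups with commutator-contractive length functions, and its soficity is discussed in \cite{HJ,KKR}. The question of whether $H$ can be represented in amenable groups is recorded in \cite{HJ} and \cite{Monod}, and Monod \cite{Monod} constructed variants of $H$ without non-trivial amenable quotients.

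We consider the broader problem of whether $H$ can be represented in an amenable finite von Neumann algebra, such as the hyperfinite $\mathrm{II}_1$ factor $\mc R$. The unitary group $\mc U(\mc R)$ contains all countable amenable groups, but it also contains non-amenable simple groups, for instance the commutator subgroup of the full group in \cite{EM}. So the problem is not decided by the quotients of $H$. The usual obstruction to representing a group in $\mc R$ is property~(T) \cite{Kirchberg,Robertson}. It is not available here, as $H$ has no infinite subgroup with property~(T).

We prove that $H$ does have a restricted form of property~(T). We identify $\T=\R/\Z$ with the unit circle by $\theta\mapsto e^{2\pi i\theta}$, so that $f(u)$ is defined whenever $u$ is a unitary and $f$ is a bounded Borel function on $\T$.

\begin{thm}\label{thm:gap}
For every $\epsilon>0$ there are $\delta>0$ and a Borel set $Z\subseteq\T$ of Lebesgue measure zero with the following property. If $\pi$ is a unitary representation of $H$ and $\xi$ is a unit vector with $\|\pi(a_i)\xi-\xi\|\leq\delta$ for all $i$, then
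$$
\|1_Z(\pi(a_i))\xi\|\geq1-\epsilon\quad\text{for all } i.
$$
In particular, the unitary representations in which some $a_i$ has absolutely continuous spectrum have a uniform spectral gap.
\end{thm}

Combining this with a tracial version of Higman's argument, we solve the problem, and also its analogue for free group factors.

\begin{thm}\label{thm:factors}
Let $M$ be one of the following von Neumann algebras:
\begin{itemize}
\item an injective finite von Neumann algebra, for example $\mc R$;
\item a free group factor $L\F_n$, where $2\leq n<\infty$.
\end{itemize}
Then every homomorphism $H\to\mc U(M)$ is trivial.
\end{thm}

The estimates behind Theorem~\ref{thm:gap} hold for a wider class of functions than matrix coefficients. Vergara \cite{Vergara1} introduced the $M_d$-approximation property and the stronger notion of $M_d$-weak amenability (see Section~\ref{sec:multipliers}). For $d=2$, these are the approximation property of Haagerup--Kraus and the weak amenability of Cowling--Haagerup. They hold for all $d$ for Baumslag--Solitar groups \cite{Vergara2} and for groups acting properly on finite-dimensional CAT(0) cube complexes \cite{Vergara1}.

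\begin{thm}\label{thm:AP}
For every $d\geq4$, the group $H$ fails the $M_d$-approximation property. In particular, it is not $M_d$-weakly amenable.
\end{thm}

Theorems~\ref{thm:gap} and~\ref{thm:AP} come from a sequence of functions on $H$ that escapes to infinity and is Cauchy in a suitable norm. Building such a sequence from estimates in small subgroups is an idea of Lafforgue \cite{Lafforgue}, applied to approximation properties by Lafforgue and de la Salle \cite{LdlS}. As in the work of Oppenheim \cite{Oppenheim} on $\mathrm{SL}(n,\Z)$, our functions are products that are altered one factor at a time. The main new ingredient is a pair of estimates in $\BS(1,2)$ (Proposition~\ref{prop:sequence}).

We have not been able to decide whether Theorem~\ref{thm:AP} holds for $d=2,3$, or whether $H$ has the Haagerup property or Kirchberg's factorization property. Our proof uses that there are exactly four generators.

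\section{Multipliers and amenable subgroups}\label{sec:multipliers}

Let $G$ be a countable group and $d\geq2$. A function $\phi\colon G\to\C$ belongs to $M_d(G)$ if there are Hilbert spaces $\mc H_0,\ldots,\mc H_d$ with $\mc H_0=\mc H_d=\C$ and bounded maps $\xi_j\colon G\to B(\mc H_j,\mc H_{j-1})$ such that
\begin{equation}\label{eq:Md}
\phi(g_1\cdots g_d)=\xi_1(g_1)\cdots\xi_d(g_d)\quad\text{for all } g_1,\ldots,g_d\in G.
\end{equation}
The norm $\|\phi\|_{M_d}$ is the infimum of $\prod_j\|\xi_j\|_\infty$. For $x\in\ell^1(G)$, put
$$
\la\phi,x\ra=\sum_{g\in G}\phi(g)x(g),\qquad
\|x\|_{X_d}=\sup\{|\la\phi,x\ra| : \|\phi\|_{M_d}\leq1\}.
$$
The completion $X_d(G)$ of $\ell^1(G)$ in this norm is a predual of $M_d(G)$; see \cite{Pisier,Vergara1}. The group $G$ has the \emph{$M_d$-approximation property} if the constant function $1$ is a weak$^*$ limit of a net of finitely supported functions. It is \emph{$M_d$-weakly amenable} if the net can be chosen bounded.

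The inclusion $M_{d+1}(G)\subseteq M_d(G)$ is contractive, and matrix coefficients of a unitary representation $\pi$ have an evident factorization \eqref{eq:Md}. Hence
\begin{equation}\label{eq:norms}
\|\pi(x)\|\leq\|x\|_{X_{d+1}}\leq\|x\|_{X_d}.
\end{equation}

Products in $\ell^1(G)$ are convolution products, and $\|x\|$ denotes the operator norm of $x$ in the left regular representation $\lambda$. This norm does not change when $G$ is replaced by a subgroup supporting $x$. The next lemma extends the classical fact that Herz--Schur multipliers on an amenable group are matrix coefficients, and it uses the same averaging.

\begin{lem}\label{lem:three}
Let $K_1,K_2,K_3$ be amenable subgroups of $G$, and let $x_j\in\ell^1(K_j)$. Then
$$
\|x_1x_2x_3\|_{X_4}\leq\|x_1\|\,\|x_2\|\,\|x_3\|.
$$
\end{lem}

\begin{proof}
Let $\phi$ be as in \eqref{eq:Md} with $d=4$, and let $\eta_j\in\ell^2(K_j)$ be non-negative unit vectors. Consider the operator matrices
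\begin{align*}
V_1&=\big[\xi_1(s)\eta_1(s)\big]_{s\in K_1} &&\text{(a row)},\\
V_j&=\big[\eta_{j-1}(k)\xi_j(k^{-1}s)\eta_j(s)\big]_{k\in K_{j-1},\,s\in K_j} &&(j=2,3),\\
V_4&=\big[\eta_3(k)\xi_4(k^{-1})\big]_{k\in K_3} &&\text{(a column)}.
\end{align*}
By the Cauchy--Schwarz inequality, $\|V_j\|\leq\|\xi_j\|_\infty$. Let $\lambda_j$ be the representation $\lambda\otimes1$ of $K_j$ on $\ell^2(K_j)\otimes\mc H_j$. For $g_j,k_j\in K_j$ we have
$$
\xi_1(g_1k_1)\,\xi_2(k_1^{-1}g_2k_2)\,\xi_3(k_2^{-1}g_3k_3)\,\xi_4(k_3^{-1})=\phi(g_1g_2g_3),
$$
and therefore
$$
V_1\lambda_1(g_1)V_2\lambda_2(g_2)V_3\lambda_3(g_3)V_4=\phi(g_1g_2g_3)\prod_{j=1}^3\la\lambda(g_j)\eta_j,\eta_j\ra .
$$
Multiply by $x_1(g_1)x_2(g_2)x_3(g_3)$ and sum over $g_1,g_2,g_3$. The left-hand side then has modulus at most $\prod_j\|\xi_j\|_\infty\prod_j\|x_j\|$. As the $\eta_j$ run through almost invariant vectors, the right-hand side tends to $\la\phi,x_1x_2x_3\ra$.
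\end{proof}

\section{The Baumslag--Solitar relation}\label{sec:BS}

Throughout this section, $t$ and $a$ are unitaries on a Hilbert space $\mc H$ with $tat^{-1}=a^2$. The sets and functions that we construct do not depend on $t$ and $a$.

We write $|E|$ for the Lebesgue measure of $E\subseteq\T$. The \emph{dyadic intervals of depth $N$} are the intervals $[k2^{-N},(k+1)2^{-N})$. For an integer $n\geq100$, we call a function $f\colon\T\to[0,1]$ \emph{$n$-thin} if it is $2^n$-Lipschitz and $\int f\leq n^{-10}$.

The Fej\'er kernel $K_D(\theta)=D^{-1}(\sin\pi D\theta/\sin\pi\theta)^2$ satisfies $\theta^2K_D(\theta)\leq1/(4D)$ for $|\theta|\leq1/2$. So if $f\colon\T\to[0,1]$ is $L$-Lipschitz, then $P=f*K_D$ is a trigonometric polynomial of degree less than $D$ with
\begin{equation}\label{eq:fejer}
0\leq P\leq1,\qquad\int P=\int f,\qquad\|f-P\|_\infty\leq\frac{L}{2\sqrt D}.
\end{equation}

We also need the matrix Hoeffding inequality \cite[Theorem~1.3]{Tropp}. Let $Y_j$ be finitely many independent random self-adjoint $r\times r$ matrices with $\E Y_j=0$ and $Y_j^2\leq A_j^2$, where the $A_j$ are fixed self-adjoint matrices. Then, for $s\geq0$, the largest eigenvalue of their sum satisfies
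\begin{equation}\label{eq:hoeffding}
\mathbb P\Big(\lambda_{\max}\Big(\sum_jY_j\Big)\geq s\Big)\leq r\exp\Big(-\frac{s^2}{8\|\sum_jA_j^2\|}\Big).
\end{equation}

The first lemma says that a thin function of $a$ and a thin function of $t$ are almost orthogonal, once a very small part of the spectrum of $a$ is removed.

\begin{lem}\label{lem:orthogonal}
Let $100\leq m\leq n$, let $f$ be $m$-thin, and let $h$ be $n$-thin. There is a union $E$ of dyadic intervals of depth $2^{5n}$ such that $|E|\leq2^{-n^2}$ and
$$
\|1_{\T\setminus E}(a)f(a)h(t)\|\leq3/m.
$$
\end{lem}

\begin{proof}
Put $D=2^{4n}$ and $P=h*K_D$, so that $\|h-P\|_\infty\leq2^{-n}$. Let $g$ be the step function whose value on each dyadic interval of depth $2n$ is the supremum of $f$ there. Then $f\leq g\leq1$ and
$$
\sigma:=\int g\leq m^{-10}+2^{m-2n}\leq m^{-2}.
$$
Let $S$ be the shift $S\delta_j=\delta_{j-1}$ on $\ell^2(\Z)$, let $p_j$ be the projection onto $\C\delta_j$, and put $A_j=P(S)p_jP(S)$. The operator $A_j$ is positive of rank one and is supported on the coordinates in $(j-D,j+D)$. We have $\sum_jA_j\leq1$ and $\|A_j\|=\int P^2\leq n^{-10}$, and hence $\sum_jA_j^2\leq n^{-10}$. Define
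$$
T(\theta)=\sum_{j=0}^{2D-1}g(2^j\theta)A_j,\qquad E=\{\theta\in\T : \|T(\theta)\|>2m^{-2}\}.
$$
We regard $T(\theta)$ as a $4D\times4D$ matrix. The number $g(2^j\theta)$ depends only on the binary digits of $\theta$ in positions $j+1,\ldots,j+2n$. As $2D+2n\leq2^{5n}$, the set $E$ is a union of dyadic intervals of depth $2^{5n}$.

We first estimate $|E|$. Let $\theta$ be uniformly distributed, and put $Y_j=(g(2^j\theta)-\sigma)A_j$ for $0\leq j<2D$. Then $\E Y_j=0$ and $Y_j^2\leq A_j^2$, and the $Y_j$ with $j$ in a fixed residue class modulo $2n$ are independent. If $\theta\in E$, then $\lambda_{\max}(\sum_jY_j)>m^{-2}\geq n^{-2}$, so the sum over one of the $2n$ residue classes has an eigenvalue larger than $1/(2n^3)$. By \eqref{eq:hoeffding},
$$
|E|\leq2n\cdot4D\cdot e^{-n^4/32}\leq2^{-n^2}.
$$

Next, put $x=1_{\T\setminus E}\,g$. We claim that for every $\theta\in\T$,
\begin{equation}\label{eq:block}
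\Big\|\sum_{j=0}^{2D-1}x(2^j\theta)A_j\Big\|\leq2m^{-2}.
\end{equation}
If the sum is non-zero, let $k\geq0$ be the least integer with $2^k\theta\notin E$. The sum is dominated by $\sum_{j=k}^{k+2D-1}g(2^j\theta)A_j$, which is conjugate to $T(2^k\theta)$ by a power of $S$. This proves \eqref{eq:block}.

It remains to transfer this bound to $t$ and $a$. Since $1$ belongs to the spectrum of $S$,
$$
\|P(t)x(a)P(t)\|\leq\|P(t\otimes S)(x(a)\otimes1)P(t\otimes S)\|.
$$
Conjugation by the unitary $\sum_jt^j\otimes p_j$ takes $t\otimes S$ to $1\otimes S$. It therefore takes the operator on the right to
$$
\sum_{j\in\Z}t^jx(a)t^{-j}\otimes A_j.
$$
Split this sum into the blocks $2Dq\leq j<2D(q+1)$, $q\in\Z$. Every block is conjugate to the block $q=0$ by a power of $t\otimes S^{-1}$. For $j\geq0$ we have $t^jx(a)t^{-j}=x(a^{2^j})$, so that block is a matrix-valued function of $a$, and its norm is at most $2m^{-2}$ by \eqref{eq:block}. Distinct blocks with $q$ of the same parity are supported on disjoint sets of coordinates. Hence $\|P(t)x(a)P(t)\|\leq4m^{-2}$.

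Since $1_{\T\setminus E}f^2\leq x$, we get $\|1_{\T\setminus E}(a)f(a)P(t)\|\leq2/m$. Replacing $P$ by $h$ costs at most $2^{-n}\leq1/m$.
\end{proof}

The exceptional set is so small that it can be covered by a thin function that is almost invariant under doubling.

\begin{lem}\label{lem:cover}
Let $n\geq100$, and let $E$ be a non-empty union of dyadic intervals of depth $N=2^{5n}$ with $|E|\leq n2^{-n^2}$. There is a $2^{6n}$-thin function $h$ such that $h=1$ on $E$ and $|h(2\theta)-h(\theta)|\leq1/n$ for all $\theta\in\T$.
\end{lem}

\begin{proof}
For integers $u,v\geq0$, put
$$
\psi_{u,v}(\theta)=1-\frac{u+v}{n}-2^{N-v}\dist(2^u\theta,2^vE),
$$
and let $h$ be the maximum of $0$ and all the $\psi_{u,v}$. Only pairs with $u+v<n$ contribute. Thus $h$ takes values in $[0,1]$, equals $1$ on $E$, and is $2^{N+n}$-Lipschitz. Note that $N+n\leq2^{6n}$. The inequality $|h(2\theta)-h(\theta)|\leq1/n$ follows from
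$$
\psi_{u,v}(2\theta)=\psi_{u+1,v}(\theta)+\frac1n,\qquad\psi_{0,v+1}(2\theta)\geq\psi_{0,v}(\theta)-\frac1n.
$$

The set $2^vE$ is a union of at most $2^N|E|$ intervals of length $2^{v-N}$, so its $2^{v-N}$-neighbourhood has measure at most $3\cdot2^v|E|$. As doubling preserves Lebesgue measure, the same bound holds for the measure of $\{\psi_{u,v}>0\}$. Hence
$$
\int h\leq3n^22^n|E|\leq3n^32^{n-n^2}\leq(2^{6n})^{-10},
$$
and $h$ is $2^{6n}$-thin.
\end{proof}

\begin{prop}\label{prop:sequence}
Let $n_0\geq100$ be an integer, and put $n_{l+1}=2^{6n_l}$. There are $n_l$-thin functions $h_l$, $l\geq0$, with $h_l(0)=1$ and the following properties.
\begin{enumerate}
\item If $k\leq l$, then $\|h_k(a)(1-h_{l+1}(a))h_l(t)\|\leq3/n_k$.
\item If $l\geq3$ and $F=\prod_{k\in I}h_k$ with $I\subseteq\{0,\ldots,l-3\}$, then
$$
\|F(t)h_l(a)-h_l(a)F(t)\|\leq2/n_{l-2}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
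Let $h_0(\theta)=\max\{0,1-2^{n_0}\dist(\theta,0)\}$. Suppose $h_0,\ldots,h_l$ have been defined. For each $k\leq l$, Lemma~\ref{lem:orthogonal} applied to $f=h_k$ and $h=h_l$ gives a set $E_k$. Let $E$ be the union of $E_0,\ldots,E_l$ and the dyadic interval of depth $2^{5n_l}$ containing $0$. Since $l+2\leq n_l$, Lemma~\ref{lem:cover} applies to $E$ with $n=n_l$. Let $h_{l+1}$ be the resulting function. As $h_{l+1}=1$ on $E$, we have $h_{l+1}(0)=1$, and (1) holds.

For (2), put $n=n_{l-2}$. The Lipschitz constant of $F$ is at most $\sum_{k\leq l-3}2^{n_k}\leq n$. By \eqref{eq:fejer}, there is a trigonometric polynomial $P$ of degree less than $n^4$, with coefficients of modulus at most $1$, such that $\|F-P\|_\infty\leq1/(2n)$. Also
$$
\|[t,h_l(a)]\|=\|h_l(a^2)-h_l(a)\|\leq1/n_{l-1}=2^{-6n}.
$$
Hence $\|[F(t),h_l(a)]\|\leq1/n+n^82^{-6n}\leq2/n$.
\end{proof}

\section{Higman's group}\label{sec:higman}

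In this section we prove Theorems~\ref{thm:gap} and~\ref{thm:AP}. Fix $n_0\geq100$, and let $n_l$ and $h_l$ be as in Proposition~\ref{prop:sequence}. All congruences are modulo $4$. A Lipschitz function has absolutely summable Fourier coefficients, so we may define
$$
z_l=h_l(a_l)=\sum_{j\in\Z}\widehat{h_l}(j)\,a_l^j\in\ell^1(H),\qquad l\geq0.
$$
The elements $z_l$ and $1-z_l$ are self-adjoint and have operator norm at most $1$. For a finite set $I$ of non-negative integers, put
$$
w_i=w_i(I)=\prod_{l\in I,\ l\equiv i}z_l\in\ell^1(\la a_i\ra),\qquad W(I)=w_2w_1w_3w_4 .
$$
The next lemma allows us to add an element to $I$, or to remove one, without changing $W(I)$ by much.

\begin{lem}\label{lem:move}
Let $k,l\in I$ satisfy $k<l$ and $k\equiv l+1$, and suppose $l+1\notin I$. If $l$ is even, suppose also that all odd elements of $I$ are at most $l-3$. Then
$$
\|W(I)-W(I\cup\{l+1\})\|_{X_4}\leq5/n_k.
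$$
\end{lem}

\begin{proof}
Put $y=1-z_{l+1}$. The difference $\Delta=W(I)-W(I\cup\{l+1\})$ is obtained from $W(I)$ by multiplying the factor $w_{l+1}$ by $y$. Write $w_l=z_lw_l'$, where $w_l'$ is the product of the remaining factors of $w_l$. Then
\begin{align*}
\Delta&=(w_2yz_l)\,w_1'\,(w_3w_4)&&\text{if } l\equiv1,\\
\Delta&=(w_2'w_1)(z_lyw_3)\,w_4+w_2'\,[z_l,w_1]\,(yw_3w_4)&&\text{if } l\equiv2,\\
\Delta&=(w_2w_1)\,w_3'\,(z_lyw_4)&&\text{if } l\equiv3,\\
\Delta&=w_2\,(w_1yz_l)(w_3w_4')+(w_2w_1y)\,[w_3,z_l]\,w_4'&&\text{if } l\equiv4.
\end{align*}
Every summand is written as a product of three factors, each supported on one of the amenable groups $B_i$.

The element $w_{l+1}$ contains the factor $z_k$. Proposition~\ref{prop:sequence}(1), with $t=\lambda(a_l)$ and $a=\lambda(a_{l+1})$, therefore gives
$$
\|z_lyw_{l+1}\|=\|w_{l+1}yz_l\|\leq3/n_k.
$$
Note that $k\leq l-3$. If $l$ is even, Proposition~\ref{prop:sequence}(2), with $t=\lambda(a_{l-1})$ and $a=\lambda(a_l)$, gives
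$$
\|[w_{l-1},z_l]\|\leq2/n_{l-2}\leq2/n_k.
$$
All other factors have norm at most $1$, and the result follows from Lemma~\ref{lem:three}.
\end{proof}

For $j\geq1$, put
$$
I_j=\{0,2,4,\ldots,6j+4\}\cup\{1,7,13,\ldots,6j+1\},\qquad W_j=W(I_j).
$$

\begin{prop}\label{prop:cauchy}
The sequence $(W_j)$ is Cauchy in $X_4(H)$, and $\|W_j-W_1\|_{X_4}\leq100/n_1$ for all $j$.
\end{prop}

\begin{proof}
We pass from $I_j$ to $I_{j+1}$ by ten applications of Lemma~\ref{lem:move}. The elements $6j-5$ and $6j+1$ of $I_j$ represent both odd residue classes. For $l=6j+4,\ 6j+6,\ 6j+8$ in turn, we make three moves.
\begin{itemize}
\item Add $l+1$, using the pair $(k,l)$ with $k\in\{6j-5,6j+1\}$ and $k\equiv l+1$. This is allowed, since the odd elements present are at most $6j+1\leq l-3$.
\item Add $l+2$, using the pair $(l-2,l+1)$.
\item Remove $l+1$. Here we apply the lemma to the set obtained after the removal, with the same pair $(k,l)$ as in the first move.
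\end{itemize}
These nine moves lead to $I_j\cup\{6j+6,6j+8,6j+10\}$. Finally we add $6j+7$, using the pair $(6j-5,6j+6)$, and arrive at $I_{j+1}$.

In each move, the smaller member of the pair is at least $6j-5$. Hence $\|W_{j+1}-W_j\|_{X_4}\leq50/n_{6j-5}$, and these bounds sum to at most $100/n_1$.
\end{proof}

Put $F_j=\prod_{l\in I_j,\,l\equiv0}h_l$, so that $w_4(I_j)=F_j(a_4)$. The functions $F_j$ decrease to a function $F\colon\T\to[0,1]$, and $\int F_j\to0$ because $\int h_l\leq n_l^{-10}$. For every unitary representation $\pi$ of $H$ and every vector $\xi$, we have
\begin{equation}\label{eq:last}
\|\pi(W_j)\xi\|\leq\|F_j(\pi(a_4))\xi\|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose $n_0$ so large that $100/n_1\leq\epsilon/2$, and let $Z=\{F>0\}$. This is a null set, since $\int F=0$. As $|1-h_l(\theta)|\leq2^{n_l}|1-e^{2\pi i\theta}|$, a vector $\xi$ as in the theorem satisfies
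$$
\|\pi(W_1)\xi-\xi\|\leq\sum_{l\in I_1}\|\pi(z_l)\xi-\xi\|\leq\delta\sum_{l\in I_1}2^{n_l}.
$$
Choose $\delta$ so that the right-hand side is at most $\epsilon/2$. By Proposition~\ref{prop:cauchy} and \eqref{eq:norms}, we have $\|\pi(W_j)\xi\|\geq1-\epsilon$ for all $j$. Letting $j\to\infty$ in \eqref{eq:last} gives
$$
1-\epsilon\leq\|F(\pi(a_4))\xi\|\leq\|1_Z(\pi(a_4))\xi\|.
$$
The statement for the other generators follows by composing $\pi$ with powers of the automorphism $a_i\mapsto a_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AP}]
Let $d\geq4$. By Proposition~\ref{prop:cauchy} and \eqref{eq:norms}, the sequence $(W_j)$ has a limit $W\in X_d(H)$. Since $\la1,W_j\ra=\prod_{l\in I_j}h_l(0)=1$, we have $\la1,W\ra=1$. On the other hand, \eqref{eq:last} for the regular representation shows that
$$
\|W_j\|_{\ell^2(H)}^2\leq\int F_j^2\to0.
$$
Hence $\la\phi,W\ra=0$ for every finitely supported $\phi$. So $1$ is not in the weak$^*$ closure of the finitely supported functions.
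\end{proof}

\section{Finite von Neumann algebras}\label{sec:finite}

We now prove Theorem~\ref{thm:factors}. In the next two statements, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$.

\begin{lem}\label{lem:trace}
Let $t,a\in\mc U(M)$ satisfy $tat^{-1}=a^2$, and let $C\subseteq\T$ be a Borel set.
\begin{enumerate}
\item If $2C\subseteq C$, then $1_C(a)$ commutes with $t$.
\item If $k\geq1$ and $2^k\theta\neq\theta$ for all $\theta\in C$, then $\tau(t^k1_C(a))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $k\geq1$, the element $t^k1_C(a)t^{-k}$ is the spectral projection of $a$ for the set $\{\theta : 2^k\theta\in C\}$. In (1), this gives $t1_C(a)t^{-1}\geq1_C(a)$. The two projections have the same trace, so they are equal.

In (2), we can partition $C$ into countably many Borel sets $C'$ with $C'\cap2^kC'=\emptyset$. The projection $q=1_{C'}(a)$ is orthogonal to $t^kqt^{-k}$, so $\tau(t^kq)=\tau(qt^kq)=0$. Now sum over the partition.
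\end{proof}

The second half of the following proof adapts the smallest prime argument used by Higman for Theorem~\ref{thm:higman}.

\begin{prop}\label{prop:dichotomy}
Let $\pi\colon H\to\mc U(M)$ be a homomorphism, and put $u_i=\pi(a_i)$. There is a projection $e\in M$ such that, for all $i$, we have $u_ie=eu_i=e$ and $1_Z(u_i)(1-e)=0$ for every Borel null set $Z\subseteq\T$.
\end{prop}

\begin{proof}
Let $Q\subseteq\T$ be the countable group of elements of odd order, and put $e_i=1_Q(u_i)$. We have $2Q=Q$, and every periodic point of the doubling map lies in $Q$. By Lemma~\ref{lem:trace}, the projection $e_{i+1}$ commutes with $u_i$, and $\tau(u_i^k(1-e_{i+1}))=0$ for all $k\geq1$. The positive measure $Z\mapsto\tau(1_Z(u_i)(1-e_{i+1}))$ is thus a multiple of Lebesgue measure. Since $\tau$ is faithful,
$$
1_Z(u_i)(1-e_{i+1})=0\quad\text{whenever } |Z|=0.
$$
Taking $Z=Q$ gives $e_i\leq e_{i+1}$ for all $i\in\Z/4\Z$. Hence the four projections are equal to a single projection $e$, which commutes with every $u_i$.

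Suppose that $u_ie\neq e$ for some $i$. Then some generator has an eigenvalue in $Q\setminus\{0\}$. Let $p$ be the smallest prime dividing the order of such an eigenvalue of any of the four generators, and choose $i$ so that it occurs for $u_{i+1}$. Let $C$ consist of the elements of $Q$ whose order is divisible by $p$, and put $q=1_C(u_{i+1})$. Then $0\neq q\leq e$, and $q$ commutes with $u_i$ by Lemma~\ref{lem:trace}(1). So $\mu(Z)=\tau(1_Z(u_i)q)$ defines a non-zero positive measure concentrated on $Q$.

Let $r$ be the multiplicative order of $2$ modulo $p$, so that $1<r<p$. If $k\geq1$ is not divisible by $r$, then $2^k\theta\neq\theta$ for all $\theta\in C$, and $\tau(u_i^kq)=0$ by Lemma~\ref{lem:trace}(2). Hence $\mu$ is invariant under translation by $1/r$. It follows that $u_i$ has two eigenvalues $\theta$ and $\theta+1/r$ in $Q$. Any prime factor of $r$ divides the order of one of them, which contradicts the choice of $p$.
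\end{proof}

We use two further results. The first is \cite[Theorem~5.1]{Bekka}: if $\pi$ is a unitary representation on $\mc H$ and $B(\mc H)$ has a state invariant under conjugation by $\pi$, then $\pi\otimes\bar\pi$ has almost invariant vectors. The second is the solution of the Peterson--Thom conjecture, obtained by combining \cite{Hayes} with \cite{BeC} or \cite{BoC}: every diffuse injective von Neumann subalgebra of $L\F_n$ is contained in a unique maximal injective one.

\begin{proof}[Proof of Theorem~\ref{thm:factors}]
A finite von Neumann algebra is a direct product of algebras with faithful normal tracial states, so we may assume that $M$ has such a state. Let $\pi\colon H\to\mc U(M)$ be a non-trivial homomorphism, and let $u_i$ and $e$ be as in Proposition~\ref{prop:dichotomy}. Then $e\neq1$.

\emph{The injective case.} Replacing $M$ by the injective algebra $(1-e)M(1-e)$, we may assume $e=0$. View $\pi$ as a representation on $L^2(M)$. Composing the trace with a conditional expectation $B(L^2(M))\to M$, we get a state invariant under conjugation by $\pi$. Hence $\pi\otimes\bar\pi$ has almost invariant vectors.

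The unitary $u_1$ has absolutely continuous spectrum. The spectral measure of $u_1\otimes\bar u_1$ at an elementary tensor is a convolution of absolutely continuous measures, so $u_1\otimes\bar u_1$ also has absolutely continuous spectrum. This contradicts Theorem~\ref{thm:gap}.

\emph{The case $M=L\F_n$.} Choose a diffuse abelian subalgebra $A\subseteq eMe$ with unit $e$, taking $A=0$ if $e=0$, and put
$$
N_i=\pi(B_i)''(1-e)\oplus A.
$$
Each $N_i$ is injective, because $B_i$ is amenable, and it contains $u_i$ and $u_{i+1}$. The intersection $N_{i-1}\cap N_i$ contains $\{u_i\}''(1-e)\oplus A$, which is diffuse by Proposition~\ref{prop:dichotomy}. Hence all four algebras $N_i$ lie in the same maximal injective subalgebra of $M$. This subalgebra contains $\pi(H)$, which contradicts the injective case.
\end{proof}

\begin{rem}
The proof gives a uniform statement. There is $\delta>0$ such that, if $\pi\colon H\to\mc U(M)$ is a homomorphism into any tracial von Neumann algebra with no non-zero invariant vector in $L^2(M)$, and $\rho$ is any unitary representation of $H$, then
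$$
\max_i\|(\pi\otimes\rho)(a_i)\xi-\xi\|\geq\delta\|\xi\|\quad\text{for every vector }\xi.
$$
Indeed, $e=0$ in this case, so $(\pi\otimes\rho)(a_1)$ has absolutely continuous spectrum.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bekka}
M.~E.~B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. \textbf{100} (1990), 383--401.

\bibitem{BeC}
S.~Belinschi and M.~Capitaine, \emph{Strong convergence of tensor products of independent G.U.E. matrices}, arXiv:2205.07695.

\bibitem{BoC}
C.~Bordenave and B.~Collins, \emph{Norm of matrix-valued polynomials in random unitaries and permutations}, arXiv:2304.05714.

\bibitem{EM}
G.~Elek and N.~Monod, \emph{On the topological full group of a minimal Cantor $\Z^2$-system}, Proc. Amer. Math. Soc. \textbf{141} (2013), 3549--3552.

\bibitem{Hayes}
B.~Hayes, \emph{A random matrix approach to the Peterson--Thom conjecture}, Indiana Univ. Math. J. \textbf{71} (2022), 1243--1297.

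\bibitem{HJ}
H.~A. Helfgott and K.~Juschenko, \emph{Soficity, short cycles and the Higman group}, arXiv:1512.02135.

\bibitem{Higman}
G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem{KKR}
M.~Kassabov, V.~Kuperberg, and T.~Riley, \emph{Soficity and variations on Higman's group}, arXiv:1712.07191.

\bibitem{Kirchberg}
E.~Kirchberg, \emph{Discrete groups with Kazhdan's property T and factorization property are residually finite}, Math. Ann. \textbf{299} (1994), 551--563.

\bibitem{Lafforgue}
V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem{LdlS}
V.~Lafforgue and M.~de~la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{Monod}
N.~Monod, \emph{Variations on a theme by Higman}, arXiv:1604.05454.

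\bibitem{Oppenheim}
I.~Oppenheim, \emph{Banach property (T) for $\mathrm{SL}_n(\Z)$ and its applications}, Invent. Math. \textbf{234} (2023), 893--930.

\bibitem{Pisier}
G.~Pisier, \emph{Are unitarizable groups amenable?}, Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math., vol.~248, Birkh\"auser, Basel, 2005, pp.~323--362.

\bibitem{Robertson}
A.~G. Robertson, \emph{Property (T) for $\mathrm{II}_1$ factors and unitary representations of Kazhdan groups}, Math. Ann. \textbf{296} (1993), 547--555.

\bibitem{Thom}
A.~Thom, \emph{About the metric approximation of Higman's group}, J. Group Theory \textbf{15} (2012), 301--310.

\bibitem{Tropp}
J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Vergara1}
I.~Vergara, \emph{The $M_d$-approximation property and unitarisability}, arXiv:2202.12198.

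\bibitem{Vergara2}
I.~Vergara, \emph{Some remarks on $M_d$-multipliers and approximation properties}, arXiv:2509.07861.

\end{thebibliography}

\end{document}
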